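\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[small,compact]{titlesec}
\usepackage{times}

\newtheorem{theorem}{Theorem}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}{Corollary}[theorem]
\newtheorem{lemma}{Lemma}[theorem]
\theoremstyle{remark}
\newtheorem*{definition}{Definition}
\newtheorem*{remark}{Remark}

\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\OO}{\mathcal{O}}

\begin{document}
\title{Settled Elements in the Dynamical Galois Groups of Critically Finite Quadratic Polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\renewcommand{\thefootnote}{}
\footnote{2020 \emph{Mathematics Subject Classification}: Primary 37P05; Secondary 11R32, 11S15, 20E08.}
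\footnote{\emph{Key words and phrases}: Arboreal Representations, Settled Elements, Wild Ramification.}
\renewcommand{\thefootnote}{\arabic{footnote}}
\setcounter{footnote}{0}

\begin{abstract}
Boston and Jones conjectured that settled elements are dense in the arboreal Galois group of a quadratic polynomial. We prove their conjecture for every critically finite quadratic polynomial over a number field and every base point outside the critical orbit. In fact, almost every element of the Galois group is settled. As a corollary, for each $\epsilon>0$ there is a set of primes of density one modulo which stable factors account for all but a proportion $\epsilon$ of the degree of every large iterate. The proof uses a $2$-adic derivation to control square classes along backward orbits.
\end{abstract}

\section{Introduction: Stable Cycles and the Factorization of Iterates}

Since the work of Odoni \cite{Odoni}, many questions about the iterates of a polynomial modulo primes have been studied through a Galois group acting on a tree. Let $K$ be a number field and let $f\in K[x]$ be quadratic. After an affine change of variable, we may write $f(x)=x^2+c$. Put $c_k=f^k(0)$, and fix a base point $\alpha\in K$ outside the critical orbit $P=\{c_1,c_2,\dots\}$. Then the roots of $f^n(x)-\alpha$ form the $n$-th level of a binary rooted tree $T$, in which $v$ lies directly above $f(v)$. The group $\GG=\Gal(\bar K/K)$ acts on $T$, and we denote its image by $G(f,\alpha)$. The cycles of a Frobenius element on level $n$ describe the factors of $f^n(x)-\alpha$ modulo the corresponding prime, which led Boston and Jones to the following notion.

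\begin{definition}
Let $g\in\Aut(T)$. A cycle of $g$ on some level of $T$ is \emph{stable} if, on every higher level, the vertices above it form a single cycle. We call $g$ \emph{settled} if the proportion of vertices of level $n$ lying in stable cycles tends to $1$.
\end{definition}

They predicted that Frobenius elements at odd primes of good reduction are settled \cite{JB}. In view of the Chebotarev density theorem, this suggests a restriction on the Galois group itself; see \cite{BJ1,BJ2}, and \cite{CL,EK} for the setting of number fields.

\begin{conjecture}[Boston--Jones]\label{conj}
The settled elements are dense in $G(f,\alpha)$.
\end{conjecture}

Open subgroups of $\Aut(T)$ have this property \cite{BJ1}, and $G(f,\alpha)$ is expected to be open when $P$ is infinite and $\alpha$ is not periodic \cite{Jones}. On the other hand, if $f$ is \emph{critically finite}, that is, if $P$ is finite, then $G(f,\alpha)$ has infinite index in $\Aut(T)$, and Conjecture \ref{conj} is a problem of its own; see also \cite{Ferraguti}.

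Earlier work on this case concerns the generic group, in which $\alpha$ is replaced by an indeterminate. The generic groups of $x^2$ and $x^2-2$ are treated by Boston and Jones \cite{BJ2} and by Cortez and Lukina \cite{CL}. The latter paper gives evidence for the other polynomials with strictly preperiodic critical point, but leaves them open. Recently Ejder and Ko\c{c}ak \cite{EK} proved density for the generic group when the critical point is periodic. By the specialization theorem of Benedetto, Ghioca, Juul and Tucker \cite{BGJT1}, they obtain Conjecture \ref{conj} for infinitely many $\alpha$ in that case.

\begin{remark}
The generic group does not account for every base point. For $f=x^2-1$ over $\mathbb{Q}$, it equals $G(f,\alpha)$ only when $\mathbb{Q}(\sqrt{-\alpha},\sqrt{1+\alpha},\zeta_8)$ has degree $16$ \cite{ABCCF}, which excludes $\alpha=1$. When $\alpha$ is periodic, $G(f,\alpha)$ even has infinite index in the generic group. We also note that the analog of Conjecture \ref{conj} for quadratic rational functions is false \cite{Ejder}.
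\end{remark}

We prove Conjecture \ref{conj} for all critically finite $f$, all $K$ and all $\alpha\notin P$ in Theorem \ref{main} of section 5. More precisely, we show that the settled elements have Haar measure one. We prove nothing about critically infinite polynomials, and the prediction for an individual Frobenius element remains open, although Corollary \ref{primes} gives an approximate form of it for almost all primes.

The idea is to follow the cycles of a random Galois element along a random path in $T$, and to show that each time the cycle splits, it has a definite chance of becoming stable. For this we need automorphisms which act in a prescribed way above one vertex of a cycle and trivially above the others. We find them in the generic group in section 2. In sections 3 and 4 we use wild ramification at $2$ to find them in $G(f,\alpha)$.

From now on $f$ is critically finite, so that $c$ is an algebraic integer. Write $r=|P|$, and let $0\le s<r$ be such that $c_{r+1}=c_{s+1}$. Thus $c_r=0$ if $s=0$, and $c_r=-c_s\neq0$ if $s\ge1$. The pairs $(s,r)=(0,1)$ and $(1,2)$ correspond to $c=0$ and $c=-2$. These two cases are elementary, and \emph{we assume $c\neq0,-2$ throughout sections 2, 3 and 4}.

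For an automorphism $h$ of a binary rooted tree, let $\sgn_k(h)\in\mathbb{F}_2$ be its parity on level $k$. Recall that $h$ acts as a single cycle on every level if and only if $\sgn_k(h)=1$ for all $k\geq1$. Such an $h$ is called an \emph{odometer}. The \emph{type} of $h$ is
\[\tau(h)=(\sgn_1(h),\dots,\sgn_r(h))\in\mathbb{F}_2^r.\]
We write $T_v$ for the subtree rooted at a vertex $v$, and $\mu$ for the group of roots of unity of $2$-power order. Up to squares in $K(v)$, the discriminant of $f^k(x)-v$ is $v-c_1$ for $k=1$, and $c_k-v$ for $k\ge2$. Hence if $g\in\GG$ fixes $v$ and $i=\sqrt{-1}$, then
\begin{equation}\label{sign}
\sgn_k(g|_{T_v})=1\quad\text{if and only if}\quad g(\sqrt{v-c_k})=-\sqrt{v-c_k}.
\end{equation}

\section{A Branching Subgroup of the Geometric Monodromy Group}

On the standard binary tree, let $\sigma$ interchange the two halves, and let $(x,y)$ act on them by $x$ and $y$. We write $x^y=y^{-1}xy$ and $[x,y]=x^{-1}x^y$. Put $I=\{1,\dots,r\}\smallsetminus\{s,r\}$, and define $a_1,\dots,a_r$ recursively by $a_{k+1}=(a_k,1)$ for $k\in I$, together with
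\[a_1=(a_r,1)\sigma\ \ \text{if } s=0,\qquad\qquad a_1=\sigma\ \text{ and }\ a_{s+1}=(a_s,a_r)\ \ \text{if } s\ge1.\]
Let $M$ be the closed group generated by the $a_k$. Pink has shown that the generic group of $f$ over $\bar K$ is conjugate to $M$, and that its field of constants lies in $K(\mu)$; see Theorem 0.3 of \cite{Pink} and the discussion following it. By specialization, for every $v\in\bar K\smallsetminus P$,
\begin{equation}\label{pink}
\text{the image of $\Gal(\bar K/K(v,\mu))$ in $\Aut(T_v)$ is conjugate to a subgroup of $M$.}
\end{equation}

The following facts are immediate from the recursion. If $s\ge1$, then the $a_k$ are involutions. The character $\sgn_k$ of $M$ depends only on the point $c_k$. The type of $a_k$ is the $k$-th basis vector $\delta_k$, so $\tau:M\to\mathbb{F}_2^r$ is the Frattini quotient, and $a_1\cdots a_r$ is an odometer. Finally, the stabilizer of level one is contained in $M\times M$ and projects onto each factor.

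For a closed normal subgroup $B$ of $M$, let $B_1$ be the group of first coordinates of the elements of $B$ fixing level one, and let $B_{d+1}=(B_d)_1$. Each $B_d$ is closed and normal in $M$. It is the group induced above any vertex of level $d$ by the stabilizer of that vertex in $B$. Branching subgroups of the discrete monodromy groups were found by Bartholdi and Nekrashevych \cite{BN}. We need some further properties, so we give a direct construction.

\begin{theorem}\label{branch}
There is a closed normal subgroup $B$ of $M$ such that
\begin{itemize}
\item[(a)] $B\times B\subset B$, and $M/B$ is solvable;
\item[(b)] $\sgn_1$ is nontrivial on $B_d$ for every $d\ge1$;
\item[(c)] $B_{d_0}=M$ for some $d_0\ge1$;
\item[(d)] $B$ is not solvable.
\end{itemize}
\end{theorem}

\begin{proof}
Unless $(s,r)=(2,3)$, let $B$ be the smallest closed normal subgroup modulo which $a_k$ is central for all $k\in I$. Then $M/B$ is a central extension of a procyclic or prodihedral group, hence solvable. The set of $\beta\in M$ with $(\beta,1)\in B$ is a closed normal subgroup, and conjugation by $a_1$ interchanges $B\times1$ and $1\times B$. So for (a), it suffices to check that $(\beta,1)\in B$ for normal generators $\beta$ of $B$.

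\textbf{(1.)} Suppose that $s=0$, or that $s\ge2$ and $r\ge4$. We claim that $M/B$ is abelian. This is clear for $s=0$. For $s\ge2$ we must show that $a_s$ and $a_r$ commute modulo $B$. If $r\ge s+2$, then $a_s=(a_{s-1},1)$ commutes with $a_r^{a_1}=(1,a_{r-1})$, and $1\in I$. If $r=s+1$, then $s\ge3$, and $a_{s-1}=(a_{s-2},1)$ commutes with $a_s^{a_1}=(1,a_{s-1})$. Hence $a_s$ commutes with $a_r^{a_2}=(a_s^{a_1},a_r)$, and $2\in I$. This proves the claim. Now given $k\in I$ and $x\in M$, choose $(x,x')\in M$. Then $([a_k,x],1)=[a_{k+1},(x,x')]\in B$.

\textbf{(2.)} Suppose that $s=1$, so that $r\ge3$. For each $l\neq r-1$ there is an element $(a_l,x')\in M$ which is central modulo $B$, namely $a_{l+1}$ if $l\le r-2$, and $a_2^{a_1}$ if $l=r$. Hence $([a_k,a_l],1)=[a_{k+1},(a_l,x')]\in B$ for $k\in I$ and $l\ne r-1$. Since $r-1\in I$, these commutators $[a_k,a_l]$ normally generate $B$.

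\textbf{(3.)} Suppose that $(s,r)=(2,3)$. Here we put $z=a_2a_3=(a_1a_2,a_3)$ and let $B$ be the closed normal subgroup generated by $[a_1,z]$. Since $a_2$ inverts $z$, the image of $z$ generates a normal subgroup of $M/B$ with prodihedral quotient, so $M/B$ is solvable. Modulo $B$, the element $a_3a_3^{a_1}=(z,z^{-1})$ equals $a_2a_2^{a_1}=(a_1,a_1)$, which commutes with $a_2$. Hence $([a_1,z],1)=[a_2,(z,z^{-1})]\in B$.

This proves (a), from which it follows that $B\subset B_1\subset B_2\subset\cdots$. In the three cases, $B$ contains $[a_1,a_2]$, $[a_1,a_2]$ and $[a_1,z]$, with first coordinates $a_1$, $a_ra_1$ and $a_3a_1a_2$ respectively. Thus $B_1$ contains an element $y$ with $\sgn_1(y)=1$, which gives (b).

For (c), let $W$ be the eventual value of $\tau(B_d)$. We must show that $W=\mathbb{F}_2^r$. For $k\in I$, the first coordinate of $[y,a_{k+1}]$ is $a_k$, so $\delta_k\in W$. If $s=0$, write $y=(y_0,y_1)\sigma$. Then $y^2$ has first coordinate $y_0y_1$, and $\sgn_r(y_0y_1)=\sgn_{r+1}(y)=\sgn_1(y)=1$, so we are done. If $s\ge1$, the first coordinate of $[y,a_{s+1}]$ has type $\delta_s+\delta_r$. As $(s,r)\ne(1,2)$, it follows that some $B_d$ contains an element $h$ with $\sgn_1(h)=0$ and $\sgn_{s+1}(h)=1$. Write $h=(h_0,h_1)$. The identity
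\[\sgn_s(h_0)+\sgn_r(h_0)=\sgn_{s+1}(h)\]
holds on the stabilizer of level one, as one checks on its generators $a_k$ and $a_k^{a_1}$, $k\ge2$. So $\tau(h_0)$ supplies the missing dimension.

Finally, for $\beta\in B$ the commutator $[a_1,(\beta,1)]$ has first coordinate $\beta$. Thus $B$ is a subquotient of the derived group of $M$, while $M$ is a subquotient of $B$ by (c). Comparing derived lengths gives (d).
\end{proof}

\section{Square Classes along a Backward Orbit}

By a \emph{backward orbit} we mean a sequence $(v_n)_{n\ge0}$ in $\bar K\smallsetminus P$ with $f(v_{n+1})=v_n$. It is \emph{aperiodic} if some $v_n$, and hence every later one, is not periodic. Independence of the classes $v-c_k$ is the usual criterion for the Galois group above $v$ to be as large as possible; see \cite{Stoll}, \cite{ABCCF} and \cite{BGJT2}. It may fail at the root of the tree, but we show that it always holds further up.

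\begin{theorem}\label{squares}
Let $L\supset K(i)$ be a number field and let $(v_n)$ be an aperiodic backward orbit.
\begin{itemize}
\item[(a)] For all large $n$, the elements $v_n-c_1,\dots,v_n-c_r$ are multiplicatively independent modulo squares in $L(v_n,\mu)$.
\item[(b)] If $(v_n')$ is an aperiodic backward orbit with $L(v_n')=L(v_n)$ for all large $n$, then $v_n'=v_n$ for all $n$.
\end{itemize}
\end{theorem}

\begin{proof}
Embed $\bar K$ in $\bar{\mathbb{Q}}_2$, with valuation $\nu$ normalized by $\nu(2)=1$. If $x$ and $y$ are integral and $\nu(x-y)=\delta>0$, then
\begin{equation}\label{contract}
\nu(f(x)-f(y))\ge\delta+\min(\delta,1),\quad\text{with equality if }\delta<1.
\end{equation}
Since $f$ permutes every finite field of characteristic $2$ containing the residue of $c$, it follows that each residue class of integers contains exactly one periodic point.

If $v_0$ is integral, let $x_n$ be the periodic point congruent to $v_n$. Otherwise, let every $x_n$ be one and the same fixed point of $f$. In both cases $f(x_{n+1})=x_n$, so the $x_n$ lie in one cycle. Put $t_n=x_n-v_n$. For large $n$, the number $\nu(t_n)$ is finite and nonzero, and $\nu(t_n)=2\nu(t_{n+1})$. This follows from \eqref{contract} in the first case and is clear in the second.

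Let $F$ be any finite extension of $\mathbb{Q}_2$ containing $L$, $v_0$ and the $x_n$, and put $F_n=F(v_n)$. For large $n$, the normalized valuation of $t_n$ in $F_n$ is a nonzero integer. It is preserved when $F_{n+1}/F_n$ is ramified, and halved otherwise. After discarding finitely many terms and enlarging $F$ to some $F_m$, we may therefore assume that every $F_{n+1}/F_n$ is a ramified quadratic extension, and that this integer is a constant $\kappa\ne0$. Note that $t_n$ is then the norm of $t_{n+1}$.

Let $\OO_n$ be the ring of integers of $F_n$, let $\pi_n$ be a uniformizer, and put $\epsilon_n=\nu(\pi_n)=2^{-n}\epsilon_0$. Let $D_n$ be the valuation of the different $\mathfrak{d}_n$ of $F_n/F$, and put $\theta_n=D_{n+1}-D_n$. We use the following standard facts \cite[Chapters III and IV]{Serre}.
\begin{itemize}
\item The trace from $F_{n'}$ to $F_n$ increases valuations by at least $D_{n'}-D_n-\epsilon_n$, and some element of $\OO_{n'}$ has trace of valuation at most $D_{n'}-D_n$.
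\item An element of $\OO_{n+1}$ and its conjugate over $F_n$ differ by an element of valuation at least $\theta_n$.
\item The rule $\phi(\pi_n)\mapsto\phi'(\pi_n)$, for $\phi\in\OO_0[X]$, defines a derivation $\partial_n:\OO_n\to\OO_n/\mathfrak{d}_n$. For $n\ge1$, the restriction of $\partial_{n+1}$ to $\OO_n$ is $\lambda_n\partial_n$, where $\nu(\lambda_n)=\theta_n$.
\end{itemize}

\begin{remark}
Wild ramification in iterated extensions is studied in \cite{AHM} and \cite{Sing}, and the growth of the different in \cite{BP}. We prove what we need directly. The use of traces below goes back to Tate \cite{Tate}, and that of norm-compatible sequences to Fontaine and Wintenberger \cite{Win}.
\end{remark}

\begin{lemma}\label{different}
$D_n\to\infty$.
\end{lemma}

\begin{proof}
Fix $k$ with $2^k\nmid\kappa$. Then $\nu(t_{n+k})\notin\nu(F_n^*)$, so $\nu(t_{n+k}-z)\le\nu(t_{n+k})=o(1)$ for all $z\in F_n$.

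On the other hand, suppose $\nu(y^2-y'^2)\ge\delta$ and $\nu(2y')\ge1/2$, where $\delta\le1$. Then one of $y\pm y'$, and hence each of them, has valuation at least $\delta/2$. Applying this $k$ times, we see for large $n$ that any two conjugates of $t_{n+k}$ over $F_n$ differ by an element of valuation at least $2^{-k}$. Choose $\lambda\in\OO_{n+k}$ whose trace to $F_n$ has valuation at most $D_{n+k}-D_n$, and put $z=\Tr(\lambda t_{n+k})/\Tr(\lambda)$. Then
\[\nu(t_{n+k}-z)\ge2^{-k}-(D_{n+k}-D_n).\]
Hence $D_{n+k}-D_n\ge2^{-k}-o(1)$, and the lemma follows.
\end{proof}

Let $\RR$ be the ring of sequences $y=(y_n)$ with $y_n\in F_n$ and $\liminf\nu(y_n)\ge0$, modulo those for which $\nu(y_n)\to\infty$. Its units are the sequences with $\nu(y_n)\to0$. By Lemma \ref{different}, the $\partial_n$ define an $\OO_0$-linear derivation on the subring of integral sequences. As $\RR$ is a localization of this subring, we obtain a derivation $\partial:\RR\to\RR$. The same construction applies with $n$ restricted to any infinite set.

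Write $v=(v_n)\in\RR$. If $A\in\OO_0[X]$ is nonzero modulo $\pi_0$, then $A(v)$ is a unit. Indeed, expand $A(v_n)$ in powers of $t_n$. The terms with unit coefficient have distinct valuations tending to $0$, and the others have valuation at least $\epsilon_0-o(1)$.

\begin{lemma}\label{unit}
$\partial v$ is a unit of $\RR$.
\end{lemma}

\begin{proof}
View $t=(t_n)$ in the inverse limit of the groups $F_n^*$ under the norm maps. Since $\kappa\neq0$, we can write $t=z^{2^a}$, where $z$ is not a square in this inverse limit. Then $z_n$ is not a square in $F_n$ for large $n$. Otherwise every $z_n$ would be a square, and by compactness the square roots could be chosen compatibly.

We claim that $\partial z$ is a unit. If not, there is $0<\eta<\epsilon_0$ with $\nu((\partial z)_n)\ge\eta$ for infinitely many $n$. Now $\OO_n/\pi_0\OO_n$ is a truncated polynomial ring in $\pi_n$ over a finite field of characteristic $2$. On this ring $\partial_n$ is the usual derivative, and the even part of any element is a square. After scaling $z_n$ by an even power of $\pi_n$, we conclude that for infinitely many $n$, the element $z_n$ is a square times $1+w_n$, where $\nu(w_n)\ge\eta/2$.

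Fix $m$ such that $z_m$ is not a square and $\sum_{j\ge m}\epsilon_j<\eta/4$. For $w\in F_{j+1}$, the norm of $1+w$ to $F_j$ is $1+w'$, where
\[\nu(w')\ge\nu(w)+\min(\nu(w),\theta_j)-\epsilon_j.\]
As we take norms of $1+w_n$ down to $F_m$, these valuations stay above $\eta/4$, and the final one is at least $\sum_{j=m}^{n-1}\min(\eta/4,\theta_j)$. By Lemma \ref{different}, this exceeds $2$ for large $n$. The norm of $1+w_n$ is then a square in $F_m$, and hence so is $z_m$. This contradiction proves the claim.

Since $\partial v=-\partial t=-2^az^{2^a-1}\partial z$, we have $\nu((\partial v)_n)\to a$. Applying $\partial_{n+1}$ to $v_n=v_{n+1}^2+c$ gives $\theta_n+a=1+a+o(1)$, so that $\theta_n\to1$. Suppose $a\ge1$, and write $t_{n+1}=y^2$ with $y\in F_{n+1}$. If $\bar y$ is the conjugate of $y$ over $F_n$, then both $\bar y-y$ and $\bar y+y$ have valuation at least $1-o(1)$. However, their product is $2v_{n+1}$, which has valuation $1+o(1)$. Hence $a=0$.
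\end{proof}

Put $b=c_1$ if $s=0$, and $b=c_s$ if $s\ge1$. We claim that $\nu(b)<1$. If $s=0$, then $c_1$ and $0$ are distinct periodic points, so $b$ is a unit. Suppose that $s\geq1$, and that the periodic point $x=c_r=-b$ has positive valuation. Then $f^s(x)\equiv c_s\equiv x$, so $f^s(x)=x$. If $s=1$, this forces $c=-2$, which is excluded. If $s\ge2$, then \eqref{contract} gives
\[\nu(2x)=\nu(f^s(x)-f^s(0))>\nu(f(x)-f(0))=2\nu(x),\]
as claimed. In particular, $2/b$ is a non-unit of $\RR$. Moreover, if $w\in\RR$ and $w^2\in1+b^2\RR$, then $w\in1+b\RR$, since $w-1$ and $w+1$ differ by $2$. Therefore
\begin{equation}\label{nearone}
w^2\in1+b^2\RR\quad\text{implies}\quad\partial(w^2)\in2b\RR.
\end{equation}
Write $u=v-c_1$, so that $u-b^2=v-f(b)$. Both are units of $\RR$.

\textbf{(a)} For $J\subset P$, put $A_J(X)=\prod_{x\in J}(X-x)$. We first show that $A_J(v_n)$ is not a square in $F_n$ for large $n$ in two cases. In each we argue by contradiction, restricting $n$ to an infinite set on which it is a square.

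If $J$ is a nonempty set of periodic points, then $A_J$ is separable modulo $\pi_0$. So $\partial(A_J(v))=A_J'(v)\partial v$ is a unit, whereas the derivative of a square lies in $2\RR$. If $J=\{c_1,f(b)\}$, then $1-b^2/u$ is a square. By \eqref{nearone}, the unit $\partial u/u^2$ lies in $(2/b)\RR$, which is absurd.

Now put $E_n=L(v_n)$. For large $n$ this is a quadratic extension of $E_{n-1}$, and the norm of $v_n-x$ is $-(v_{n-1}-f(x))$ for $x\in P$. Suppose that $A_J(v_n)$ is a square in $E_n$, with $n$ large and $J\ne\emptyset$. Taking norms replaces $n$ by $n-1$, and $J$ by the set of points having exactly one preimage in $J$. After $s$ steps only periodic points remain, so by the first case the set must have become empty. This means that $s\ge1$ and that at some stage $j$ we had $J=\{c_s,-c_s\}$. Then $A_J(v_j)=v_{j-1}-c_{s+1}$ is a square in $E_j=E_{j-1}(\sqrt{v_{j-1}-c_1})$. Hence either $v_{j-1}-c_{s+1}$ or $(v_{j-1}-c_1)(v_{j-1}-c_{s+1})$ is a square in $E_{j-1}$, and we have excluded both. This proves independence in $E_n$.

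It remains to adjoin $\mu$. Let $n$ be large and let $\zeta$ generate $\mu\cap E_{n-1}$. If $\mu\cap E_n$ is larger, then $v_{n-1}-c_1$ is $\zeta$ times a square in $E_{n-1}$. So $v_{n-2}-c_2$ is the norm of $\zeta$, up to squares in $E_{n-2}$. If $\zeta\in E_{n-2}$, this norm is a square. If not, it is $-\zeta^2$, which lies in the square class of $v_{n-2}-c_1$. Both possibilities contradict independence in $E_{n-2}$. Hence a single $\zeta$ generates $\mu\cap E_n$ for all large $n$. The only quadratic extension of $E_n$ inside $E_n(\mu)$ is then $E_n(\sqrt\zeta)$, and we finish by applying the previous paragraph with $L(\sqrt\zeta)$ in place of $L$.

\textbf{(b)} We may use the same fields $F_n$, and hence the same ring $\RR$, for both orbits. Put $u'=v'-c_1$. For large $n$ we have $E_n(\sqrt{v_n-c_1})=E_n(\sqrt{v_n'-c_1})$, so $(v_n-c_1)/(v_n'-c_1)$ is a square in $E_n$. Taking norms, the same holds with any $c_k$ in place of $c_1$. Thus
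\[\frac{u}{u'}\qquad\text{and}\qquad\frac{1-b^2/u}{1-b^2/u'}\]
are squares in $\RR$. We take logarithmic derivatives and use \eqref{nearone}, obtaining
\[\frac{\partial u}{u}\equiv\frac{\partial u'}{u'}\qquad\text{and}\qquad\frac{\partial u}{u}\cdot\frac1{u-b^2}\equiv\frac{\partial u'}{u'}\cdot\frac1{u'-b^2}\pmod{(2/b)\RR}.\]
Since $\partial u/u$ is a unit, it follows that $u\equiv u'$. So there is $0<\delta\le1/2$ with $\nu(v_n-v_n')\ge\delta$ for all large $n$. Then also $\nu(v_n+v_n')\ge\delta$, and hence $\nu(v_{n-1}-v_{n-1}')\ge\nu(v_n-v_n')+\delta$ for all large $n$. This forces $v_n=v_n'$.
\end{proof}

\section{Independence of Conjugate Subtrees}

An \emph{end} of $T$ is a backward orbit starting at $\alpha$. The ends form a compact space with a uniform probability measure, and at most one of them fails to be aperiodic. We write $\GG[n]$ for the open normal subgroup of $\GG$ fixing level $n$ pointwise.

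\begin{definition}
A vertex $w$ of $T$ is \emph{full} if $\Gal(\bar K/K(w,\mu))$ acts on $T_w$ as a conjugate of $M$.
\end{definition}

Galois conjugates of a full vertex are full. By \eqref{sign}, \eqref{pink}, Theorem \ref{squares}(a), and the fact that $\tau$ is the Frattini quotient of $M$, \emph{every aperiodic end passes through a full vertex}.

When $w$ is full, we identify $T_w$ with the standard tree so that the group in question is $M$. For a vertex $x$ of $T_w$, let $B^x$ be the copy of $B$ acting on $T_x$ and trivially elsewhere on $T_w$. It lies in $M$ by Theorem \ref{branch}(a). An open subgroup of $\GG$ fixing $w$ induces on $T_w$ a group containing an open subgroup of $M$. So for all $x$ of sufficiently high level, this group contains $B^x$, as well as an element which fixes $x$ and acts on $T_x$ as an odometer.

A cycle will in general pass through several conjugates of $T_w$. The next theorem lets us act on one of them alone.

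\begin{theorem}\label{indep}
Let $w_1,\dots,w_m$ be distinct full vertices of level $n$ which are conjugate over $K$. Let $N$ be the subgroup of $\GG[n]$ acting trivially on $T_{w_2},\dots,T_{w_m}$. Then every orbit of $N$ on the ends through $w_1$ is open.
\end{theorem}

\begin{proof}
Call a closed subgroup of $\GG[n]$ \emph{almost normal} if it is normalized by an open subgroup. We begin with a form of the double commutator argument for branch groups \cite{Grig}.

\begin{lemma}\label{support}
Let $w$ be a full vertex of level $n$, and let $H$ and $H'$ be almost normal. The set of ends through $w$ moved by $H$ is open and closed, and the orbits of $H$ on it are open. If both $H$ and $H'$ move an end $e$ through $w$, then so does the closure of $[H,H']$.
\end{lemma}

\begin{proof}
Let $U\subset\GG[n]$ be an open subgroup normalizing $H$. The orbits of $U$ on the ends through $w$ are open, and the set in question is a union of them. Hence it is open and closed.

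Suppose that $h\in H$ moves $e$, and let $x$ be a vertex of $e$ of high level, so that $hx\ne x$. Let $\beta_1,\beta_2\in U$ act on $T_w$ as elements of $B^x$. Then $[h,\beta_1]\in H$ acts on $T_x$ as $\beta_1$, so $[[h,\beta_1],\beta_2]\in H$ acts on $T_w$ as $[\beta_1,\beta_2]$. Thus the image of $H$ in $\Aut(T_w)$ contains the derived group of $B^x$, which is nontrivial.

An element of $U$ acting as an odometer on $T_x$ identifies the ends through $x$ with $\mathbb{Z}_2$. The orbits of $H$ cut this set into closed pieces which are permuted by translations. The pieces are therefore the cosets of a closed subgroup. We have just seen that this subgroup is nontrivial, so it is open.

If $H'$ also moves $e$, then the image of $[H,H']$ contains the second derived group of $B^x$ for every high $x$ on $e$. This group is nontrivial by Theorem \ref{branch}(d). So the closure of $[H,H']$, which is almost normal, moves ends arbitrarily close to $e$. By the first assertion it moves $e$.
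\end{proof}

Returning to the theorem, there is nothing to prove if $m=1$. By the lemma and iterated commutators, it suffices to treat two vertices $w=w_1$ and $w'=w_2$, and to show that $N$ moves every end $e=(v_j)$ through $w$.

Suppose that $N$ fixes $e$. We will attach to $e$ an end through $w'$, in the manner of the reconstruction theorems of Rubin \cite{Rubin} and of Lavreniuk and Nekrashevych \cite{LN}. For a vertex $y$ of $T_{w'}$, let $R_y$ be the subgroup of $\GG[n]$ fixing every end which passes through $w'$ but not through $y$. It is almost normal and contains $N$. If $y$ and $y'$ are distinct vertices of the same level $j$, then $[R_y,R_{y'}]\subset N$. By Lemma \ref{support}, at most one $R_y$ of level $j$ moves $e$.

We claim that exactly one does when $j$ is large. The groups $R_y$ of level $j$ generate a normal subgroup $R$ of $\GG[n]$, whose image in $\Aut(T_{w'})$ contains $\prod_yB^y$. Let $U\subset\GG[j]$ be the subgroup fixing $\mu$. Then $\GG[n]/U$ is solvable, and $U$ acts on each $T_y$ through $M$. As $M/B$ is solvable and $N\subset R$, it follows that $\GG[n]/R$ is solvable. If no $R_y$ moved $e$, then by Lemma \ref{support} the group $R$ would act trivially on $T_x$ for all high $x$ on $e$. The stabilizer of $x$ in $\GG[n]$ would then act on $T_x$ through a solvable group. But this group contains $B$, contrary to Theorem \ref{branch}(d).

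Let $y_j$ be the vertex of level $j$ so obtained. Since $R_y\subset R_{f(y)}$, the $y_j$ lie on an end through $w'$. By uniqueness, an element of $\GG[n]$ which fixes $e$ also fixes every $y_j$. In other words, there is a number field $L\supset K(i)$ such that every $y_j$ lies in $\bigcup_kL(v_k)$.

For $k_0$ large, $\Gal(\bar K/L(v_{k_0}))$ contains an odometer of $T_{v_{k_0}}$. A cyclic transitive group has only one system of blocks of each size, so the only fields between $L(v_{k_0})$ and $L(v_k)$ are the $L(v_{k'})$ with $k_0\le k'\le k$. Replacing $L$ by $L(v_{k_0})$, we find that each $L(y_j)$ is one of the fields $L(v_k)$. In both towers the degree eventually doubles at every step, so there is an integer $a$ with $L(y_j)=L(v_{j+a})$ for all large $j$. Both orbits are aperiodic, since their degrees are unbounded. Theorem \ref{squares}(b) now gives $y_j=v_{j+a}$ for large $j$.

Finally, $w$ and $w'$ are full and conjugate, so $y_j$ and $v_j$ both have degree $2^{j-n}[K(w):K]$ over $K$. Hence $a=0$ and $w'=w$, a contradiction.
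\end{proof}

\section{Almost All Elements Are Settled}

We now allow every critically finite $f$. Jones and Boston modeled the types of successive cycles by a Markov process \cite{JB}, and Goksel, Xia and Boston later observed that some of the expected transitions can be missing \cite{GXB}. For our purposes a lower bound for the probability of reaching one type will suffice.

\begin{theorem}\label{main}
Let $K$ be a number field, let $f\in K[x]$ be a critically finite quadratic polynomial, and let $\alpha\in K\smallsetminus P$. Then the settled elements of $G(f,\alpha)$ have Haar measure one. In particular, Conjecture \ref{conj} holds for $(f,\alpha)$.
\end{theorem}

\begin{proof}
Choose $g\in\GG$ and an end $e=(v_j)$ independently and uniformly at random. Let $C_j$ be the cycle of $g$ containing $v_j$. Either $|C_{j+1}|=2|C_j|$ or $|C_{j+1}|=|C_j|$, and in the second case we say that \emph{step $j$ splits}. The end $e$ passes through a stable cycle if and only if finitely many steps split. By Fubini's theorem, it suffices to show that this happens almost surely.

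\textbf{(1.)} Suppose that $c=0$ or $c=-2$. In the first case, the ends are the compatible systems of $2^n$-th roots of $\alpha$. In the second, write $\alpha=u+u^{-1}$ with $u\ne\pm1$. The ends then correspond, via $y\mapsto y+y^{-1}$, to the compatible systems of $2^n$-th roots of $u$. Either way they may be identified with $\mathbb{Z}_2$, and $g$ acts by an affine map with multiplier $\pm\chi(g)$, where $\chi$ is the $2$-adic cyclotomic character.

Almost surely $a=\chi(g)^2\neq1$. Then $g^2$ fixes at most one end, and for any other end $x$,
\[\nu(g^{2k}x-x)=\nu\Big(\frac{a^k-1}{a-1}\Big)+\nu(g^2x-x)=\nu(k)+\nu(g^2x-x).\]
Hence $|C_j|/2^j$ is bounded below, and finitely many steps split.

\textbf{(2.)} Suppose that $c\neq0,-2$. Almost every end passes through a full vertex. So we may fix a full vertex $w$, say of level $n$, and condition on $v_n=w$ and on the coset $g\GG[n]$. Let $w=w_1,\dots,w_m$ be the vertices of $C_n$, and let $N$ be the normal subgroup of $\GG[n]$ defined in Theorem \ref{indep}. By that theorem and compactness, there is $n_1\ge n$ such that the following hold for every vertex $x$ of $T_w$ of level at least $n_1$: the ends through $x$ lie in a single orbit of $N$, and $B^x$ lies in the image of $\GG[n]$.

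Let $\mathcal{F}_j$ be the $\sigma$-algebra generated by the sequence $v_j,gv_j,g^2v_j,\dots$. These form a filtration, and $\mathcal{F}_{j+1}$ determines whether step $j$ splits. Given $\mathcal{F}_j$, the element $g$ is uniformly distributed in a coset of the group $S_j\subset\GG[n]$ fixing $C_j$ pointwise.

Let $\tau_j$ be the type of $g^{|C_j|}$ on $T_{v_j}$. Step $j$ splits if and only if the first coordinate of $\tau_j$ is $0$. Counting cycles shows that the $k$-th coordinate of $\tau_j$ is the parity of $g$ on the vertices of level $j+k$ above $C_j$. Hence, given $\mathcal{F}_j$, the vector $\tau_j$ is uniformly distributed in a coset of the image $\Lambda_j$ of the homomorphism
\[S_j\to\mathbb{F}_2^r,\qquad h\mapsto\sum_{v\in C_j}\tau(h|_{T_v}).\]

\begin{lemma}\label{types}
Suppose that step $j'$ splits for some $n_1\le j'<j$, and that steps $j,\dots,j+d-1$ all split, where $d\ge1$. Then $\Lambda_{j+d}\supset\tau(B_d)$.
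\end{lemma}

\begin{proof}
Put $p=v_j$. Since step $j'$ splits, the sibling of $v_{j'+1}$ is not in $C_{j'+1}$. So there is a vertex $p'\notin C_j$ of level $j$ above $v_{n_1}$, and we may choose $\rho\in N$ with $\rho p=p'$. Given $\beta\in B_d$, choose $h_0\in\GG[n]$ acting on $T_w$ as an element of $B^p$ which fixes $v_{j+d}$ and induces $\beta$ above it. Put
\[h=h_0\rho h_0^{-1}\rho^{-1}\in N.\]
Then $h$ acts trivially on $T_{w_2},\dots,T_{w_m}$. On $T_w$ it is trivial outside $T_p\cup T_{p'}$, and on $T_p$ it agrees with $h_0$. The cycle $C_{j+d}$ does not meet $T_{p'}$, and it meets $T_p$ only in $v_{j+d}$, because $|C_{j+d}|=|C_j|$. Hence $h\in S_{j+d}$, and its image is $\tau(\beta)$.
\end{proof}

We first note that almost surely some step fails to split. Indeed, if $j\geq n_1+2$ and every step before $j$ has split, then step $j$ splits with conditional probability $1/2$, by Lemma \ref{types} and Theorem \ref{branch}(b). So almost surely $|C_j|\ge2$ for large $j$. In that event $g^{|C_j|}$ is a square, hence fixes $i$, and \eqref{sign} shows that its $k$-th sign on $T_{v_j}$ depends only on $c_k$. Thus $C_j$ is stable as soon as $\tau_j=(1,\dots,1)$.

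Let $E$ be the event that finitely many steps split. Suppose that $|C_j|\ge2$, that step $j$ splits, and that some step $j'$ with $n_1\le j'<j$ splits. By Lemma \ref{types} and Theorem \ref{branch}(b), the next $d_0-1$ steps all split with conditional probability $2^{1-d_0}$. If they do, then $\tau_{j+d_0}$ is uniformly distributed in $\mathbb{F}_2^r$, by Theorem \ref{branch}(c). Therefore
\[\mathbb{P}(E\mid\mathcal{F}_{j+1})\ge2^{1-d_0-r}.\]
At almost every point outside $E$, this inequality holds for infinitely many $j$. However, $E$ lies in the $\sigma$-algebra generated by all the $\mathcal{F}_j$, so L\'evy's zero-one law says that the left side tends to $0$ at almost every point outside $E$. Hence $E$ has probability one.
\end{proof}

As an application, we return to the factorization problem which motivated the conjecture. A polynomial $q$ over a residue field of $K$ is \emph{$f$-stable} if $q\circ f^k$ is irreducible for all $k\ge0$.

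\begin{corollary}\label{primes}
Let $K$, $f$ and $\alpha$ be as in Theorem \ref{main}, and let $\epsilon>0$. For all primes $\mathfrak{p}$ of $K$ outside a set of natural density zero, the $f$-stable factors of $f^n(x)-\alpha$ modulo $\mathfrak{p}$ have total degree at least $(1-\epsilon)2^n$ for all large $n$.
\end{corollary}

\begin{proof}
Discard the finitely many primes which divide $2$, or at which some $\alpha-c_k$ is not a unit. Modulo each remaining prime, every $f^n(x)-\alpha$ is separable, and its $f$-stable factors correspond to the stable cycles of Frobenius.

Let $Y_n\subset\GG$ be the set of elements whose stable cycles cover a proportion at least $1-\epsilon$ of level $n$. By the discriminant formula in section 1, whether a cycle of level $n$ is stable is decided at level $n+r+1$. Hence $Y_n$ is open and closed, and it is invariant under conjugation. The sets $Y_n$ increase with $n$, and their measures tend to $1$ by Theorem \ref{main}. The Chebotarev density theorem completes the proof.
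\end{proof}

\begin{remark}
A monic quadratic polynomial in $\mathbb{Z}[x]$ is critically finite exactly when it is conjugate to $x^2$, $x^2-1$ or $x^2-2$. Theorem \ref{main} covers all of these with base point $0$, provided the iterates are separable. This includes $(x+1)^2-2$, which corresponds to the pair $(x^2-1,1)$ mentioned in the introduction.
\end{remark}

\begin{thebibliography}{99}
\small

\bibitem{ABCCF} F. Ahmad, R. L. Benedetto, J. Cain, G. Carroll and L. Fang, \emph{The arithmetic basilica: a quadratic PCF arboreal Galois group}, J. Number Theory 238 (2022).

\bibitem{AHM} W. Aitken, F. Hajir and C. Maire, \emph{Finitely ramified iterated extensions}, Int. Math. Res. Not. (2005), no. 14, 855--880.

\bibitem{BP} M. Barcau and V. Pa\c{s}ol, \emph{Iterated extensions and the ramification dichotomy}, arXiv:2606.29310.

\bibitem{BN} L. Bartholdi and V. Nekrashevych, \emph{Iterated monodromy groups of quadratic polynomials, I}, Groups Geom. Dyn. 2 (2008), 309--336.

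\bibitem{BGJT1} R. L. Benedetto, D. Ghioca, J. Juul and T. J. Tucker, \emph{Specializations of iterated Galois groups of PCF rational functions}, Math. Ann. (2025).

\bibitem{BGJT2} R. L. Benedetto, D. Ghioca, J. Juul and T. J. Tucker, \emph{Arboreal Galois groups of postcritically finite quadratic polynomials: the periodic case}, arXiv:2411.06745; \emph{the strictly preperiodic case}, preprint (2025).

\bibitem{BJ1} N. Boston and R. Jones, \emph{Arboreal Galois representations}, Geom. Dedicata 124 (2007), 27--35.

\bibitem{BJ2} N. Boston and R. Jones, \emph{The image of an arboreal Galois representation}, Pure Appl. Math. Q. 5 (2009), 213--225.

\bibitem{CL} M. I. Cortez and O. Lukina, \emph{Settled elements in profinite groups}, Adv. Math. 404 (2022), 108424.

\bibitem{Ejder} \"O. Ejder, \emph{Galois theory of quadratic rational functions with periodic critical points}, J. Number Theory 280 (2026), 212--245.

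\bibitem{EK} \"O. Ejder and D. Ko\c{c}ak, \emph{Settled elements in arboreal Galois groups of quadratic PCF polynomials}, arXiv:2604.04524.

\bibitem{Ferraguti} A. Ferraguti, \emph{Uncountably many settled elements are never Frobenius elements}, arXiv:2610.27997.

\bibitem{GXB} V. Goksel, S. Xia and N. Boston, \emph{A refined conjecture for factorizations of iterates of quadratic polynomials over finite fields}, Exp. Math. 24 (2015), 304--311.

\bibitem{Grig} R. I. Grigorchuk, \emph{Just infinite branch groups}, in: New Horizons in pro-$p$ Groups, Birkh\"auser, 2000, 121--179.

\bibitem{Jones} R. Jones, \emph{Galois representations from pre-image trees: an arboreal survey}, Publ. Math. Besan\c{c}on (2013), 107--136.

\bibitem{JB} R. Jones and N. Boston, \emph{Settled polynomials over finite fields}, Proc. Amer. Math. Soc. 140 (2012), 1849--1863.

\bibitem{LN} Y. Lavreniuk and V. Nekrashevych, \emph{Rigidity of branch groups acting on rooted trees}, Geom. Dedicata 89 (2002).

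\bibitem{Odoni} R. W. K. Odoni, \emph{The Galois theory of iterates and composites of polynomials}, Proc. London Math. Soc. 51 (1985), 385--414.

\bibitem{Pink} R. Pink, \emph{Profinite iterated monodromy groups arising from quadratic polynomials}, arXiv:1307.5678.

\bibitem{Rubin} M. Rubin, \emph{On the reconstruction of topological spaces from their groups of homeomorphisms}, Trans. Amer. Math. Soc. 312 (1989), 487--538.

\bibitem{Serre} J.-P. Serre, \emph{Local Fields}, Grad. Texts in Math. 67, Springer, 1979.

\bibitem{Sing} M. O.-S. Sing, \emph{A dynamical analogue of Sen's theorem}, Int. Math. Res. Not. (2023).

\bibitem{Stoll} M. Stoll, \emph{Galois groups over $\mathbb{Q}$ of some iterated polynomials}, Arch. Math. 59 (1992), 239--244.

\bibitem{Tate} J. Tate, \emph{$p$-divisible groups}, in: Proceedings of a Conference on Local Fields, Springer, 1967, 158--183.

\bibitem{Win} J.-P. Wintenberger, \emph{Le corps des normes de certaines extensions infinies de corps locaux; applications}, Ann. Sci. \'Ecole Norm. Sup. 16 (1983), 59--89.

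\end{thebibliography}

\end{document}
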